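\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\eps}{\varepsilon}

\title{Uniqueness and non-uniqueness for Radon transforms\\ with smooth positive weights of finite order}
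\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Radon transform $R_W$ along hyperplanes in $\R^d$ when the weight $W(x,\theta)$ is smooth, positive, and polynomial of degree at most $m$ in the direction $\theta$. We prove that all such transforms are injective on compactly supported functions if and only if $d=2$ or $m\le 3$. In the plane we also obtain the support theorem, with no assumption of smallness, symmetry or analyticity in $x$. It follows from a new unique continuation theorem for planar elliptic operators of any order without lower order terms, in which the characteristic roots are unrestricted. For each $d\geq 3$ we construct an infinitely smooth positive weight of degree four whose transform annihilates a non-zero function in $C_0^\infty(\R^d)$. The planar injectivity result extends to simple Riemannian surfaces.

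\medskip
\noindent\textbf{Keywords:} weighted Radon transforms, injectivity, non-injectivity, unique continuation, multiple characteristics

\medskip
\noindent\textbf{AMS Mathematics Subject Classification:} 44A12, 35B60, 35J30, 53C65
\end{abstract}

\section{Introduction}
The subject of this work is the weighted Radon transform
\begin{equation}\label{rad}
R_Wf(s,\theta)=\int\limits_{x\theta=s}W(x,\theta)f(x)\,dx,\qquad s\in\R,\ \theta\in\Sp^{d-1},\ d\ge2,
\end{equation}
acting on compactly supported $f$. Our standing assumption, unless we say otherwise, is
\begin{equation}\label{pos}
W\in C^\infty(\R^d\times\Sp^{d-1}),\qquad W>0 .
\end{equation}

The basic question is which weights make $R_W$ injective. Injectivity is known for real-analytic weights \cite{BQ87}, for smooth rotation invariant weights \cite{Qui83}, and for functions of small support \cite{LB73}, \cite{MQ85}. In the plane it is also known for attenuated transforms and their relatives \cite{ABK98}, \cite{Nov02}, \cite{BS04}. See \cite{JR26} for a recent survey.

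On the other hand, Boman \cite{Bom93} showed that \eqref{pos} alone does not suffice for $d=2$. Goncharov and Novikov constructed positive weights with non-trivial kernel in higher dimensions. Their weights are discontinuous in \cite{GN17a}, continuous and rotation invariant for $d=3$ in \cite{GN17b}, and H\"older continuous, for ray transforms, in \cite{GN17c}. None of these higher-dimensional weights is smooth everywhere.

We say that $W$ has \emph{order at most $m$} if
\begin{equation}\label{fin}
W(x,\cdot)\text{ is the restriction to $\Sp^{d-1}$ of a polynomial of degree at most $m$, for every }x .
\end{equation}
Thus $W$ is a finite Fourier series, or a finite sum of spherical harmonics, in $\theta$. Such weights are the basis of the inversion methods for emission tomography developed in \cite{Kun92}, \cite{Nov14}, \cite{GuN14} for $d=2$ and in \cite{Gon17} for $d\ge3$. In particular, Novikov \cite{Nov14} reduced the inversion of $R_W$ in the plane to a first order differential system. The injectivity results of these works restrict the size of the higher harmonics of $W$. To our knowledge it has remained open whether such restrictions are needed.

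In the present work we settle this question in every dimension:
\begin{center}
\emph{$R_W$ is injective for all $W$ satisfying \eqref{pos}, \eqref{fin} if and only if $d=2$ or $m\le3$.}
\end{center}
The positive result in the plane is Theorem~\ref{t.plane}, which includes the support theorem. The result for $d\geq 3$ is Theorem~\ref{t.high}. It improves the regularity of the hyperplane counterexamples of \cite{GN17a}, \cite{GN17b} to $C^\infty$, with polynomial dependence on $\theta$. By \cite{Qui83}, rotation invariance is necessarily lost in this improvement.

Theorem~\ref{t.plane} rests on a result about differential equations, Theorem~\ref{t.ucp}. It states that every planar elliptic operator $\sum_{|\alpha|=m}a_\alpha(x)\partial^\alpha$ with smooth complex coefficients has the unique continuation property, and so does its transpose. The classical planar results restrict the characteristic roots, which are simple in \cite{Car39}, at most double in \cite{Wat73}, and at most triple, under further conditions, in \cite{Wat71}. When lower order terms are present some restriction is unavoidable, by the examples of Pli\'s \cite{Pli61}; see also \cite[Section 13.6]{Hor83}. We show that without lower order terms no restriction is needed. The main new point is that the variation of the roots, which are in general only H\"older continuous, is dominated by the Laplacian of a convex function. This function then serves as part of a Carleman weight.

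Several ideas are borrowed. The regularized diagonalization in Section~\ref{s.prop} is analogous to the quasi-symmetrizers of hyperbolic theory \cite{DS98}. Lemma~\ref{l.roots} is related to the Sobolev regularity of roots proved in \cite{PR18}, although we do not use that result. As in \cite{Bom93} and \cite{GN17b}, our counterexample is a series of oscillating layers to which the weight is adjusted afterwards. Passing from one wave to the next is the method of Pli\'s \cite{Pli61}, who constructed a real fourth order elliptic equation with a compactly supported solution. That example cannot be used directly, because a Radon transform leaves no freedom in the lower order terms. We correct the principal part instead, by a local formula in the spirit of \cite[Section 2.3.8]{Gro86}.

Section~\ref{s.prelim} contains preliminaries. The main results are stated, and reduced to auxiliary statements, in Sections~\ref{s.plane}--\ref{s.surf}. The auxiliary statements are proved in Sections~\ref{s.prop}--\ref{s.waves}.

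\section{Some preliminaries}\label{s.prelim}
\paragraph{Notations.} We write $\mathcal E'$ and $L^p_0$ for compactly supported distributions and compactly supported $L^p$ functions. The letters $C,c$ denote positive constants that may change from line to line. For a field of homogeneous polynomials $F(x,\theta)=\sum_{|\alpha|=m}F_\alpha(x)\theta^\alpha$ we put
\begin{equation}
\Div F=\sum_{|\alpha|=m}\partial^\alpha F_\alpha .
\end{equation}

\paragraph{Reduction to a differential equation.} Let $W$ have order at most $m$, and let $m'=\max(2,2\lfloor m/2\rfloor)$. The even part $\tW(x,\theta)=\frac12(W(x,\theta)+W(x,-\theta))$ is the restriction to $\Sp^{d-1}$ of a homogeneous polynomial of degree $m'$ in $\theta$. We denote this polynomial by $\tW$ as well. The operator $f\mapsto\Div(f\tW)$ is elliptic exactly when $\tW$ has no zeros on $\R^d\times\Sp^{d-1}$.

\begin{lem}\label{l.red}
Let $W$ have finite order. Suppose that $W$ is smooth and $f\in\mathcal E'$, or that $W$ is continuous and $f\in L^1_0$.
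\begin{enumerate}
\item[(i)] If $R_Wf=0$ on the hyperplanes disjoint from a compact convex set $K$, possibly empty, then $\Div(f\tW)=0$ outside $K$.
\item[(ii)] If $W=\tW$ and $\Div(fW)=0$, then $R_Wf=0$.
\end{enumerate}
\end{lem}
\begin{proof}
For the classical Radon transform $R$ we have $R\partial^\alpha=\theta^\alpha\partial_s^{|\alpha|}R$. Hence
\[
R\big(\Div(f\tW)\big)=\partial_s^{m'}R_{\tW}f,\qquad 2R_{\tW}f(s,\theta)=R_Wf(s,\theta)+R_Wf(-s,-\theta).
\]
Helgason's support theorem \cite[Chapter I]{Hel11} says that $g\in\mathcal E'$ is supported in $K$ if $Rg$ vanishes on the hyperplanes disjoint from $K$. This gives (i). Part (ii) holds because $R_Wf$ has compact support in $s$.
\end{proof}

\paragraph{Roots of polynomials.} For unordered $m$-tuples $Z=\{\zeta_a\}$, $Z'=\{\zeta'_a\}$ of complex numbers, let $d(Z,Z')$ be the minimum of $\max_a|\zeta_a-\zeta_a'|$ over all numberings. If $Z,Z'$ are the roots of monic polynomials $\Pi,\Pi'$ of degree $m$ with bounded coefficients, then
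\begin{equation}\label{hold}
d(Z,Z')\le C|\Pi-\Pi'|^{1/m},
\end{equation}
where $|\cdot|$ is a norm on the coefficients; see \cite[Section 1.3]{RS02}.

\paragraph{Semialgebraic sets.} We call a function $g$ on $\R^2$ \emph{admissible} if
\begin{equation}\label{adm}
g(x)=\Gamma(x_1)\pm x_2\quad\text{or}\quad g(x)=\Gamma(x_2)\pm x_1,\qquad \Gamma\text{ convex and $1$-Lipschitz on }\R .
\end{equation}
We use the following fact:

\emph{In a semialgebraic family of subsets of $\R^2$, every member with empty interior is covered by the zero sets of a bounded number of admissible functions, the bound depending only on the family.}

Indeed, apply cell decomposition with parameters and uniform finiteness \cite[Chapters 3, 7]{vdD98}. Such a member is then a union of boundedly many points, vertical intervals, and graphs of $C^2$ functions $h$ for which $h'$, $h''$ and $|h'|-1$ have constant signs. Where $|h'|>1$ we interchange the axes. Each arc is then extended by tangent rays.

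\section{Main results for $d=2$}\label{s.plane}
\begin{thm}\label{t.plane}
Let $W\in C^\infty(\R^2\times\Sp^1;\C)$ have finite order, and let $\tW$ have no zeros; this holds, for example, if $W>0$. Let $f\in\mathcal E'(\R^2)$, and let $K$ be compact and convex. If $R_Wf=0$ on all lines disjoint from $K$, then $\supp f\subset K$. In particular, $R_W$ is injective on $\mathcal E'(\R^2)$.
\end{thm}

By \cite{Bom93}, the assumption of finite order cannot be omitted.

\begin{thm}\label{t.ucp}
Let $\Omega\subset\R^2$ be open and connected, and let $m\geq1$. Let $a_\alpha\in C^\infty(\Omega;\C)$, $|\alpha|=m$, satisfy $\sum a_\alpha(x)\xi^\alpha\ne0$ for all $x\in\Omega$, $\xi\in\R^2\setminus\{0\}$. Suppose that
\begin{equation}\label{two.eq}
\sum_{|\alpha|=m}a_\alpha\,\partial^\alpha f=0\qquad\text{or}\qquad\sum_{|\alpha|=m}\partial^\alpha(a_\alpha f)=0\qquad\text{in }\Omega .
\end{equation}
If $f$ vanishes on a non-empty open set, then $f\equiv0$.
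\end{thm}

Theorem~\ref{t.plane} follows from Lemma~\ref{l.red} and Theorem~\ref{t.ucp} with $\Omega=\R^2\setminus K$. We derive Theorem~\ref{t.ucp} from a statement about first order systems.

\subsection{First order systems}
Let
\begin{equation}\label{Pi}
\Pi(x,\zeta)=\zeta^m+\sum_{j<m}\pi_j(x)\zeta^j,\qquad \pi_j\in C^\infty(\Omega;\C),
\end{equation}
and let $Z(x)$ be the $m$-tuple of its roots. Let $\mathcal V$ be the space of polynomials in $\zeta$ of degree less than $m$. Let $A(x):\mathcal V\to\mathcal V$ be multiplication by $\zeta$ modulo $\Pi(x,\cdot)$, so that the eigenvalues of $A(x)$ are $Z(x)$.

\begin{prop}\label{p.sys}
Let $\Omega$ be connected, and suppose that $\Pi(x,\cdot)$ has no real roots for $x\in\Omega$. Let $u$ be a smooth solution of one of the systems
\begin{align}
\partial_2u&=A\,\partial_1u+p_1(x,A)u+p_2(x,A)\partial_\zeta u, && u:\Omega\to\mathcal V,\label{sys1}\\
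\partial_2u&=A^t\partial_1u, && u:\Omega\to\mathcal V^*,\label{sys2}
\end{align}
where $p_1,p_2$ are polynomials in $A$ with coefficients continuous in $x$. If $u$ vanishes on a non-empty open set, then $u\equiv0$.
\end{prop}

Section~\ref{s.prop} contains the proof. It relies on the following lemma, which is established in Section~\ref{s.roots}.

\begin{lem}\label{l.roots}
Let the coefficients of $\Pi$ be smooth near the closed unit disc $D$, and put $\beta=1/(2m)$. There are admissible functions $g_l$ and numbers $c_l\ge0$, $l\in\mathbb N$, with $\sum c_l<\infty$, such that the function $\kappa=\sum_lc_l|g_l|^{\beta-1}$, with values in $(0,\infty]$, satisfies
\begin{equation}\label{kappa}
\kappa(x)\ge1,\qquad d(Z(x),Z(y))\le\kappa(x)|x-y|\qquad\text{for all }x\neq y\text{ in }D .
\end{equation}
\end{lem}

\subsection{Derivation of Theorem~\ref{t.ucp}}
By ellipticity $f$ is smooth. Put $\pi_j=a_{(m-j,j)}/a_{(0,m)}$. Then $\Pi$ has no real roots.

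For the first equation in \eqref{two.eq}, define $u:\Omega\to\mathcal V^*$ by $\langle u,\zeta^j\rangle=\partial_1^{m-1-j}\partial_2^jf$, $j<m$. Then \eqref{sys2} holds, so $u\equiv0$. Hence $f$ is a polynomial, and therefore $f\equiv0$.

For the second equation put $F_j=a_{(m-j,j)}f$, so that $\sum_j\partial_1^{m-j}\partial_2^jF_j=0$. Let $Q\subset\Omega$ be an open rectangle with sides parallel to the axes, containing a point $x^0$ near which all $F_j$ vanish. We claim that there is a smooth $u:Q\to\mathcal V$, vanishing near $x^0$, such that
\begin{equation}\label{pot}
(\partial_2-\zeta\partial_1)u=\sum_{j=0}^mF_j\zeta^j .
\end{equation}
We argue by induction on $m$; the case $m=0$ is trivial. Put $w=-\int_{x_1^0}^{x_1}F_m\,dx_1$ and subtract $(\partial_2-\zeta\partial_1)(w\zeta^{m-1})$ from the right-hand side. This preserves the hypotheses and makes $F_m=0$. Now $\sum_{j<m}\partial_1^{m-1-j}\partial_2^jF_j$ is a function of $x_2$ alone that vanishes near $x_2^0$. Write it as $g^{(m)}(x_2)$ with $g=0$ near $x^0_2$, and subtract $(\partial_2-\zeta\partial_1)(g\zeta^{m-1})$. The inductive hypothesis then applies, and the claim follows.

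The right-hand side of \eqref{pot} equals $a_{(0,m)}f\,\Pi$. Reducing modulo $\Pi$ gives \eqref{sys1} with $p_1=p_2=0$. So $u=0$, and hence $f=0$, on $Q$. Thus $\Omega\setminus\supp f$ is closed in $\Omega$, and Theorem~\ref{t.ucp} follows.

\section{Main results for $d\ge3$}\label{s.high}
\begin{thm}\label{t.high}
Let $d\ge3$.
\begin{enumerate}
\item[(i)] If $W$ is continuous, positive and of order at most $3$, then $R_W$ is injective on $L_0^p(\R^d)$ for $p>1$.
\item[(ii)] There exist a non-zero real $f\in C_0^\infty(\R^d)$ and an even weight $W$ of order $4$, satisfying \eqref{pos} and equal to $1$ for large $|x|$, such that $R_Wf\equiv0$.
\end{enumerate}
\end{thm}

Part (i) is a short consequence of classical theory. We may assume that $p<\infty$. Here $\tW=\sum a_{ij}(x)\theta_i\theta_j$ with $(a_{ij})$ continuous and positive definite. If $R_Wf=0$, then $\sum\partial_i\partial_j(a_{ij}f)=0$ by Lemma~\ref{l.red}. Take an open ball $B\supset\supp f$ and $g\in C_0^\infty(B)$. By \cite[Theorem 9.15]{GT01}, the equation $\sum a_{ij}\partial_i\partial_jv=g$ has a solution $v\in W^{2,p'}(B)$, where $p'=p/(p-1)$. Hence $\int fg=0$, and so $f=0$.

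The rest of this section proves (ii). A \emph{quartic field} is a smooth field of homogeneous polynomials of degree four in $\theta$, and $\theta$ is regarded as a covector. We write $P_Wf=\Div(fW)$. By Lemma~\ref{l.red} it suffices to solve $P_Wf=0$ with a quartic field $W$ that is positive for $\theta\ne0$. We first build $f$ and a positive field $W^*$ for which $P_{W^*}f$ is small. Then we remove the error by changing $W^*$.

\subsection{Three auxiliary lemmas}
Let $\partial_\phi=x_1\partial_2-x_2\partial_1$. The first two lemmas turn an error into a correction of the weight.

\begin{lem}\label{l.prim}
There are a differential operator $\mathcal B$ of order at most $3$ with polynomial coefficients, taking functions to quartic fields, and numbers $\gamma_n=O(n^{-7})$, with the following property. If $\partial_\phi r=inr$ and $n\ge4$, then $r=\Div(\gamma_n\mathcal Br)$.
\end{lem}

\begin{lem}\label{l.div}
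On an open subset of $\R^d$ let $f=\rho\cos\Theta$, where $\rho>0$ and $\Theta$, with values in $\R/2\pi\mathbb Z$, are smooth and $\nabla\Theta\ne0$. Let $\nu=\nabla\Theta/|\nabla\Theta|$, and let $e$ be a smooth vector field orthogonal to $\nu$. Put
\begin{equation}\label{Hmu}
H=\nu\cdot\partial_ee=-\frac{\Hess\Theta(e,e)}{|\nabla\Theta|},\qquad \mu=\sum_{i,j}\nu_i\partial_j(\nu_ie_j-\nu_je_i).
\end{equation}
Suppose that a real quartic field $G$ and smooth real functions $h_1,h_2$ satisfy
\begin{equation}\label{normal}
G(x,\nu(x))=\partial_eh_1+\mu h_1+Hh_2 .
\end{equation}
Then $\Div G=\Div(fb)$ for a real quartic field $b$. Moreover, $\rho b$ is obtained from $(G,h_1,h_2)$ by a linear differential operator. Its coefficients are universal polynomials in $\cos\Theta$, $\sin\Theta$, $|\nabla\Theta|^{-1}$, $e$, and derivatives of $\Theta$ and $e$.
\end{lem}

The third lemma describes how a wave turns from growth to decay.

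\begin{lem}\label{l.model}
There exist $S>1$, $\gamma\in\R$, smooth even real functions $V(s)>0$ and $p(s)$, and a positive quartic form $F(s;\eta_1,\tau)=\sum_{j=0}^4F_j(s)\eta_1^{4-j}\tau^j$ with smooth coefficients, such that
\begin{align}
&Ve^{ip}=e^{(i\gamma-1)|s|},\quad F=\big((\tau\mp\gamma\eta_1)^2+\eta_1^2\big)^2\quad\text{for }\pm s\ge S,\label{m1}\\
&p''\ne0\quad\text{on }[-1,1],\label{m2}\\
&\sum_{j=0}^4i^{4-j}\partial_s^j\big(F_jVe^{ip}\big)=0\quad\text{on }\R .\label{m3}
\end{align}
\end{lem}

For the proofs of these three lemmas see Section~\ref{s.aux}.

\subsection{Construction of the waves}
Let $\T=\R/2\pi\mathbb Z$. Embed $\T^{d-2}$ as a hypersurface in the half-space $\{x_1>0,\ x_2=0\}$, and rotate it in the $(x_1,x_2)$-plane. This embeds $\T^{d-1}$ in $\R^d$; the embedding of $\T^{d-2}$ is obtained in the same way, starting from a circle. Near this torus we use coordinates $(y,t)\in\T^{d-1}\times[-t_*,t_*]$, $t_*\le1$, where $t$ is the signed distance and $\partial_{y_1}=\partial_\phi$.

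We write covectors as $\theta=\eta\cdot dy+\tau\,dt$, and put $\eta'=(\eta_2,\dots,\eta_{d-1})$. In these coordinates $P_W$ equals $W(y,t;\partial_y,\partial_t)$ plus lower order terms. If $W$ does not depend on $y_1$, then $P_W$ commutes with $\partial_{y_1}$.

With $\gamma$ from Lemma~\ref{l.model}, let
\begin{equation}\label{Wpm}
\begin{split}
W^+(t;\eta,\tau)&=\big((\tau-\gamma\eta_1)^2+|\eta|^2\big)^2+2(\eta_2-t\eta_1)\eta_1^2(\tau-\gamma\eta_1),\\
W^-(t;\eta,\tau)&=W^+(-t;\eta,-\tau).
\end{split}
\end{equation}
These fields are positive for $|t|\le1$, because $|a^2bc|\le\frac18$ and $|a^3c|\le\frac13$ when $a^2+b^2+c^2=1$.

By the implicit function theorem, the equation
\[
(\tau-\gamma)^2+1+\omega^2=\xi\sqrt{-2(\tau-\gamma)},\qquad \sqrt{-2i}=1-i,
\]
has an analytic solution $\hat\tau(\omega,\xi)$ near $(0,0)$ with
\begin{equation}\label{tauhat}
\hat\tau(0,0)=\gamma+i,\qquad\partial_\xi\hat\tau(0,0)=-\tfrac12(1+i).
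\end{equation}
Let $\eta=(1,\omega,0,\dots,0)$ and $\xi^2=\omega-t$. Then $\tau=\hat\tau(\omega,\xi)$ is a root of $W^+$, and at this root
\begin{equation}\label{Wtau}
\partial_\tau W^+=\xi\big(4+4i+O(|\omega|+|\xi|)\big).
\end{equation}

Fix a large integer $k_0$. For $k\ge k_0$ put
\begin{equation}\label{param}
\begin{gathered}
n_k=k^{20},\qquad\delta_k=k^{-5/4},\qquad\vartheta_k=k^{-19},\qquad t_{k_0}=0,\qquad t_{k+1}=t_k+\delta_k,\\
\omega_k=\lfloor n_k(t_k+1/k)\rfloor/n_k,\qquad\Lambda_k=n_k(1,\omega_k,0,\dots,0)\in\mathbb Z^{d-1},\qquad I_k=[t_k-\delta_k,t_k+2\delta_k].
\end{gathered}
\end{equation}
In this section and in Section~\ref{s.waves}, constants do not depend on $k$ or $k_0$, and $o(1)$ refers to $k_0\to\infty$, uniformly in $k\ge k_0$. A family of functions indexed by $k$ is \emph{negligible} if each of its derivatives is $O(k^{-N})$ for every $N$.

We have $t_\infty:=\lim t_k=o(1)$, and $\omega_k-t=(1+o(1))/k$ on $I_k$. On $I_k$ define
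\begin{equation}\label{Phi}
\tau_k(t)=\hat\tau(\omega_k,\sqrt{\omega_k-t}),\qquad\Phi_k=i\Lambda_k\cdot y+in_k\int_{t_k}^t\tau_k\,dt+\lambda_k,\qquad E_k(t)=e^{\Re\Phi_k}.
\end{equation}
The real constants $\lambda_k$ are fixed by $\lambda_{k_0}=0$ and $E_k(t_{k+1})=E_{k+1}(t_{k+1})$. From \eqref{tauhat} we get
\begin{equation}\label{tauder}
\tau_k=\gamma+i+o(1),\qquad\tau_k'=\big(\tfrac14(1+i)+o(1)\big)\sqrt k .
\end{equation}

Next, $\omega_{k+1}-\omega_k=(1+o(1))k^{-5/4}$. Hence $\sqrt{\omega_{k+1}-t}-\sqrt{\omega_k-t}=(\frac12+o(1))k^{-3/4}$ for $|t-t_{k+1}|\le2\vartheta_{k+1}$. Since $n_{k+1}/n_k=1+O(1/k)$, for these $t$ we have
\[
\Big(\log\frac{E_{k+1}}{E_k}\Big)'=n_k\Im\tau_k-n_{k+1}\Im\tau_{k+1}=\big(\tfrac14+o(1)\big)n_kk^{-3/4}.
\]
As $n_k\vartheta_k=k$, it follows that
\begin{equation}\label{ratio}
(E_{k+1}/E_k)^{\pm1}\le\exp(-ck^{1/4})\qquad\text{for }\ \tfrac12\vartheta_{k+1}\le\pm(t_{k+1}-t)\le2\vartheta_{k+1}.
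\end{equation}
So the wave with index $k$ dominates before $t_{k+1}$, and the next wave dominates after it.

\begin{lem}\label{l.waves}
For large $k_0$ there are smooth functions $u_k^+=e^{\Phi_k}a_k$ on $\T^{d-1}\times I_k$, with $a_k$ independent of $y_1$, such that:
\begin{enumerate}
\item[(i)] $a_k-1$ and each of its derivatives in the variables $(y,t/\delta_k)$ are $O(k^{-1/5})$;
\item[(ii)] $e^{-\Phi_k}P_{W^+}u_k^+$ is negligible;
\item[(iii)] $P_{W^+}u_k^+=0$ for $|t-t_j|\le2\vartheta_j$, $j=k,k+1$.
\end{enumerate}
\end{lem}

The proof, given in Section~\ref{s.waves}, uses only that the lower order terms of $P_{W^+}$ are smooth and independent of $y_1$. After replacing $t$ by $-t$ it therefore also gives waves $u_k^-$ for $W^-$, with phases $\Phi_k(y,-t)$.

\subsection{Construction of $f$}
Let $\chi_k(t)$ equal $1$ on $[t_k-\vartheta_k,\,t_{k+1}+\vartheta_{k+1}]$ and have support in $(t_k-2\vartheta_k,\,t_{k+1}+2\vartheta_{k+1})$. We choose it so that each derivative is bounded by a power of $k$. Put $n=n_{k_0}$, $\Lambda=\Lambda_{k_0}$ and $s=nt$. Let $\chi(s)\in[0,1]$ be smooth, equal to $1$ for $|s|\le S$ and to $0$ for $|s|\ge S+1$. For $\pm t\ge0$ define
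\begin{align}
v_{k_0}&=\chi(s)V(s)e^{ip(s)+i\Lambda\cdot y}+(1-\chi(s))\chi_{k_0}(|t|)u_{k_0}^\pm,\qquad v_k=\chi_k(|t|)u_k^\pm\quad(k>k_0),\label{vk}\\
W^*&=\chi(s)\big(F(s;\eta_1,\tau)+|\eta'|^4\big)+(1-\chi(s))W^\pm,\label{Wstar}\\
f&=\Re\sum_{k\ge k_0}v_k .\label{f}
\end{align}
At most two terms of \eqref{f} are non-zero at any point. For $k>k_0$ we have $E_k\le\exp(Ck-\frac12n_{k-1}\delta_{k-1})$ on $\supp\chi_k$, and each differentiation costs only a power of $k$. Hence $f\in C_0^\infty(\R^d)$, with support in $\{|t|\le t_\infty\}$. Clearly $f\not\equiv0$. Also $W^*\ge c|\theta|^4$.

Put $r_k=P_{W^*}v_k$. Then $\partial_\phi r_k=in_kr_k$, so Lemma~\ref{l.prim} gives
\begin{equation}\label{G}
P_{W^*}f=\Div G\quad\text{for }|t|<t_\infty,\qquad G=\Re\sum_k\gamma_{n_k}\mathcal Br_k .
\end{equation}
Consider the pairwise disjoint shells
\begin{equation}\label{shells}
U_0=\{|s|<S+2\},\qquad U_k^\pm=\{t_k+\tfrac12\vartheta_k<\pm t<t_{k+1}-\tfrac12\vartheta_{k+1}\},\quad k\ge k_0 .
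\end{equation}
By Lemma~\ref{l.waves}(iii), all $r_k$ vanish outside the sets $\{|s|\le S+1\}$ and $\{t_j+\vartheta_j\le|t|\le t_{j+1}-\vartheta_{j+1}\}$, $j\ge k_0$. So $G$ is a sum of fields with compact supports in the shells \eqref{shells}.

\subsection{Construction of $W$}
In each shell we find a small compactly supported field $b$ with $\Div G=\Div(fb)$.

\paragraph{The shells $U_k^\pm$.} We treat $U_k^+$; the case of $U_k^-$ is the same with $-t$ in place of $t$. By \eqref{ratio} and Lemma~\ref{l.waves}(ii), the field $G/E_k$ is negligible on $U_k^+$. Also $\sum_jv_j=e^{\Phi_k}\tilde a$ there, with $\tilde a-a_k$ negligible. Thus $f=\rho\cos\Theta$, where
\[
\rho=E_k|\tilde a|,\qquad\Theta=\Im\Phi_k+\arg\tilde a .
\]
We have $\partial_{y_1}\Theta=n_k+o(1)$ and $cn_k\le|\nabla\Theta|\le Cn_k$. The vector field
\[
e=\partial_t-(\partial_t\Theta/\partial_{y_1}\Theta)\,\partial_{y_1}
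\]
is bounded and orthogonal to $\nabla\Theta$.

The second derivatives of $\arg\tilde a$ are $O(\delta_k^{-2})$. The Euclidean Hessian of $\Theta$ differs from its Hessian in the coordinates $(y,t)$ by $O(n_k)$. So \eqref{tauder} gives
\[
\Hess\Theta(e,e)=n_k\Re\tau_k'+O(n_k)=\big(\tfrac14+o(1)\big)n_k\sqrt k .
\]
Hence $|H|\ge1$ for large $k_0$. We apply Lemma~\ref{l.div} with $h_1=0$ and $h_2=G(x,\nu)/H$. All coefficients involved, and their derivatives, are bounded by powers of $k$. The resulting field $b$ is therefore negligible, and it is supported in $\supp G$.

\paragraph{The shell $U_0$.} Here we use $\hat x=nx$ as Euclidean coordinates, which multiplies $\Div$ by a constant. We also use the curvilinear coordinates $(Y,s)=(ny,nt)$. The Jacobian matrix of this change of variables and its inverse are bounded, and the higher derivatives are $O(1/n)$. In this paragraph $o(1)$ includes all derivatives in $\hat x$.

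By \eqref{m1}, \eqref{tauder} and Lemma~\ref{l.waves}(i), on $U_0$ we have
\[
v_{k_0}=e^{i\Lambda\cdot y}\big(Ve^{ip}+o(1)\big),\qquad\Lambda/n=(1,0,\dots,0)+o(1),\qquad W^*|_{\eta'=0}=F+o(1).
\]
Up to $O(1/n)$, the divergence may be computed in the coordinates $(Y,s)$. So \eqref{m3} gives $n^{-4}r_{k_0}=o(1)$. Since $\mathcal B$ has order at most $3$ and $\gamma_n=O(n^{-7})$, we get $G=o(1)$.

Now $f=\rho\cos\Theta$ with $\rho=V+o(1)$ and $\Theta=\Lambda\cdot y+p(s)+o(1)$. Take $e=\partial_s-(\partial_s\Theta/\partial_{Y_1}\Theta)\partial_{Y_1}$. All derivatives of $\Theta$ and $e$ are bounded, $|\nabla\Theta|\ge c$, and $\Hess\Theta(e,e)=p''+o(1)$. By \eqref{m2}, $|H|\ge c$ for $|s|\le1$.

The variable $s$ is a parameter on the integral curves of $e$. Integrating along these curves, we solve
\[
\partial_eh^\pm+\mu h^\pm=G(x,\nu),\qquad h^\pm=0\ \text{ for }\pm s\ge S+1 .
\]
The range of $s$ is bounded, so $h^\pm=o(1)$. Put $h_1=\chi_+h^++\chi_-h^-$, where $\chi_\pm(s)$ is smooth, equal to $1$ for $\pm s\ge1$ and to $0$ for $\pm s\le\frac12$. Then $G(x,\nu)-\partial_eh_1-\mu h_1$ is supported in $\{|s|\le1\}$. Dividing it by $H$ gives a function $h_2=o(1)$ for which \eqref{normal} holds. Lemma~\ref{l.div} yields $b=o(1)$, supported in $\{|s|\le S+1\}$.

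\paragraph{Conclusion.} Let $b$ now denote the sum of all these fields, extended by zero. It is negligible on $U_k^\pm$, so it is smooth across $|t|=t_\infty$. Moreover $\sup|b|=o(1)$. Fix $k_0$ so large that $W^*-b$ is positive and $t_\infty<t_*/2$. By \eqref{G}, $\Div(f(W^*-b))=0$.

Let $\tilde\chi(t)\in[0,1]$ be smooth, supported in $(-t_*,t_*)$ and equal to $1$ on $[-t_*/2,t_*/2]$. Put
\begin{equation}
W=\tilde\chi\,(W^*-b)+(1-\tilde\chi)|\theta|^4 .
\end{equation}
Then $W$ is a positive quartic field on $\R^d$ and $P_Wf=0$. This proves Theorem~\ref{t.high}(ii).

\section{Extension to the case of Riemannian surfaces}\label{s.surf}
Let $(M,g)$ be a simple surface, that is, a compact simply connected surface with strictly convex boundary and without conjugate points. For a weight $W$ on the unit circle bundle $SM$ and a maximal unit speed geodesic $\gamma$, put
\[
I_Wf(\gamma)=\int W(\gamma(t),\dot\gamma(t))f(\gamma(t))\,dt .
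\]
The order and the even part of $W$ are defined on each circle as before.

\begin{cor}\label{c.surf}
If $W\in C^\infty(SM;\C)$ has finite order and its even part has no zeros, then $I_W$ is injective on $C^\infty(M)$.
\end{cor}
\begin{proof}
Let $I_Wf=0$. Reversing the geodesics, we may replace $W$ by its even part. This is the restriction to $SM$ of a symmetric tensor field $w(x,v)$ of even degree $m\ge2$.

We use the tensor tomography theorem of \cite{PSU13}. It states that on a simple surface a smooth symmetric $m$-tensor field with zero integrals over all maximal geodesics has the form $Xh$. Here $X$ is the geodesic vector field on $TM$, and $h$ is a smooth symmetric $(m-1)$-tensor field vanishing on $\partial M$. Thus $Xh=fw$.

Extend $g$ and $w$ to a slightly larger connected open surface, keeping $w(x,v)\ne0$ for $v\ne0$. Extend $f$ and $h$ by zero. Since $h|_{\partial M}=0$, the equation $Xh=fw$ still holds in the sense of distributions.

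In a chart put $u(x,\zeta)=h(x,(-\zeta,1))$. At $v=(-\zeta,1)$ we have $\partial_{v^1}h=-\partial_\zeta u$ and $\partial_{v^2}h=(m-1)u-\zeta\partial_\zeta u$. Hence
\[
(\partial_2-\zeta\partial_1)u-p_1u-p_2\partial_\zeta u=f\,w(x,(-\zeta,1)),
\]
where $p_1,p_2$ are polynomials in $\zeta$ formed from the Christoffel symbols. The polynomial $w(x,(-\zeta,1))$ is a non-zero multiple of a monic polynomial $\Pi$ of degree $m$ without real roots. Reducing modulo $\Pi$ gives \eqref{sys1}. This system is elliptic with smooth coefficients, so $u$ is smooth. Since $h=0$ outside $M$, Proposition~\ref{p.sys}, applied chart by chart, gives $h\equiv0$. Hence $f\equiv0$.
\end{proof}

Simplicity enters only through the theorem of \cite{PSU13}. The corollary therefore holds on every compact surface on which the conclusion of that theorem is valid; see \cite{Ste26} for recent work on non-trapping surfaces.

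\section{Proof of Proposition~\ref{p.sys}}\label{s.prop}
Suppose that $u\not\equiv0$. Then there is an open disc in $\Omega\setminus\supp u$ whose boundary contains a point of $\supp u$. After a translation and a dilation, this point is $0$ and the closed unit disc $D$ lies in $\Omega$. Let $R$ be the radius of the first disc, and let $R\mathbf n$ be its center. Fix a compact set $K\subset\C\setminus\R$ containing a neighborhood of all roots $Z(x)$, $x\in D$.

We shall choose a large $M$, then a small $r$, and finally let $\lambda\to\infty$. The constants $C,c$ do not depend on $M,r,\lambda$. We write $D_\rho=\{|x|<\rho\}$ and $L_z=\partial_2-z\partial_1$. The operators $L_z\overline{L_z}$, $z\in K$, are real and uniformly elliptic.

\subsection{The weight function}
Take $g_l,c_l,\kappa$ from Lemma~\ref{l.roots}, and let $r\le\min(1,R/2)$. The set $g_l(D_r)$ is an interval of length at most $3r$. On it define $F_l$ by $F_l''(\sigma)=|\sigma|^{\beta-1}$, with $F_l'=0$ at the left endpoint and $F_l(g_l(0))=0$. Then $F_l$ is convex and $0\le F_l'\le Cr^\beta$. So $F_l\circ g_l$ is convex. By \eqref{adm}, one of its two pure second derivatives equals $|g_l|^{\beta-1}$, and the other is a non-negative measure. Therefore $\psi=\sum c_lF_l\circ g_l$ satisfies on $D_r$
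\begin{equation}\label{psi}
\psi\text{ is convex},\qquad\psi(0)=0,\qquad|\nabla\psi|\le Cr^\beta,\qquad\Delta\psi\ge\kappa .
\end{equation}
By convexity, $L_z\overline{L_z}\psi\ge c\Delta\psi\ge c\kappa$ for $z\in K$, in the sense of distributions.

On $D_{3r/4}$ put $h(x)=r\,(r/|x-r\mathbf n|)^{\sigma_0}$. We fix $\sigma_0$, depending only on $K$, so large that $L_z\overline{L_z}h\ge0$ for $z\in K$. Then $|\nabla h|\le C$.

For $x\in\supp u$ we have $|x|^2\ge2R\,x\cdot\mathbf n$, and so $|x-r\mathbf n|^2\ge r^2+|x|^2/2$. Hence $h\le h(0)-c_1r$ on $\supp u\setminus D_{r/2}$, where $c_1=1-(8/9)^{\sigma_0/2}$.

Given $M$, choose $r$ so small that $M|\nabla\psi|\le c_1/2$. Then $\varphi=h+M\psi$ satisfies on $D_{3r/4}$
\begin{gather}
|\nabla\varphi|\le C,\qquad L_z\overline{L_z}\varphi\ge cM\kappa\quad(z\in K),\label{phi1}\\
\varphi\le\varphi(0)-c_1r/2\quad\text{on }\supp u\setminus D_{r/2}.\label{phi2}
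\end{gather}

\subsection{A covering adapted to the roots}
Let $\osc(x,\rho)$ be the diameter, in the metric $d$, of the set $\{Z(y):|y-x|\le\rho\}$. For $\lambda^{-1/2}<r/4$ and $x\in D_{3r/4}$ put
\begin{equation}
\ell(x)=\max\{\rho\le\lambda^{-1/2}:\ \rho\,\osc(x,\rho)\le1/\lambda\},\qquad\eps(x)=\frac1{\lambda\ell(x)} .
\end{equation}
Inclusion of discs gives $\ell(y)\ge\ell(x)-|x-y|$, so $\ell$ is $1$-Lipschitz. By \eqref{hold}, $\ell\ge c\lambda^{-m/(m+1)}$. Thus
\begin{equation}\label{eps}
\osc(x,\ell(x))\le\eps(x),\qquad\lambda^{-1/2}\le\eps\le C\lambda^{-1/(m+1)},\qquad\eps^{-1}\le\ell^{-1}.
\end{equation}
If $\ell(x)<\lambda^{-1/2}$, then $\ell\,\osc(x,\ell)=1/\lambda$ by continuity, while $\osc(x,\ell)\le2\kappa(x)\ell$ by \eqref{kappa}. If $\ell(x)=\lambda^{-1/2}$, then $\lambda\ell^2=1$ and $\kappa\geq 1$. In both cases
\begin{equation}\label{key}
\kappa(x)\ge\frac1{2\lambda\ell(x)^2}.
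\end{equation}

Choose a maximal disjoint family of discs $B(x_i,\ell_i/32)$, where $x_i\in D_{r/2}$ and $\ell_i=\ell(x_i)$. Put $\eps_i=\eps(x_i)$. Since $\ell$ is $1$-Lipschitz, the discs $B_i'=B(x_i,\ell_i/8)$ cover $D_{r/2}$. For the same reason, the discs $B_i=B(x_i,\ell_i/4)\subset D_{3r/4}$ have bounded overlap, and $\ell$ is comparable to $\ell_i$ on $B_i$.

\subsection{Approximate diagonalization}
Fix $i$, and write $\eps=\eps_i$ and $Z(x_i)=\{\zeta_a\}$. Choosing the points one at a time, we find $z_1,\dots,z_m$ with
\[
|z_a-\zeta_a|\le2m\eps,\qquad|z_a-z_b|\ge\eps\quad(a\ne b).
\]
For large $\lambda$ they lie in $K$. Define $T_i:\mathcal V\to\C^m$ by
\begin{equation}
(T_iu)_a=\frac{u(z_a)}{\prod_{b\ne a}(z_a-z_b)},\qquad\text{so that}\qquad T_i^{-1}v=\sum_av_a\prod_{b\ne a}(\zeta-z_b).
\end{equation}
Both maps have norm at most $C\lambda^{m/2}$.

The coefficient of $\zeta^{m-1}$ in $T_i^{-1}v$ is $\sum_bv_b$. Therefore
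\[
\big(T_iA(y)T_i^{-1}v\big)_a=z_av_a-\frac{\Pi(y,z_a)}{\prod_{b\ne a}(z_a-z_b)}\sum_bv_b .
\]
For $y\in B_i$ the roots of $\Pi(y,\cdot)$ can be numbered so that $|\zeta_b(y)-z_b|\le C\eps$. Then $|z_a-\zeta_b(y)|\le C|z_a-z_b|$ for $b\ne a$, and the fraction above is $O(\eps)$. The matrix $T_i\partial_\zeta T_i^{-1}$ has off-diagonal entries $(z_a-z_b)^{-1}$ and diagonal entries $\sum_{b\ne a}(z_a-z_b)^{-1}$. Hence
\begin{equation}\label{diag}
T_iA(y)T_i^{-1}=\operatorname{diag}(z_a)+O(\eps)\quad(y\in B_i),\qquad T_i\partial_\zeta T_i^{-1}=O(\eps^{-1}).
\end{equation}

Now suppose that $B_i$ meets $B_j$. Then $\eps_j$ is comparable to $\eps$, and the points $z'_a$ belonging to $j$ can be numbered so that $|z_a-z_a'|\le C\eps$. The entries of $T_iT_j^{-1}$ are
\[
\prod_{l\ne b}(z_a-z'_l)\Big/\prod_{l\ne a}(z_a-z_l).
\]
For $l\ne a$ we have $|z_a-z_l'|\le C|z_a-z_l|$. For $a\ne b$ we also have $|z_a-z'_a|\le C|z_a-z_b|$. Thus
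\begin{equation}\label{comp}
\|T_iT_j^{-1}\|\le C\qquad\text{if }B_i\cap B_j\ne\emptyset .
\end{equation}

Put $v^i=T_iu$ in the case \eqref{sys1}, and $v^i=(T_i^{-1})^tu$ in the case \eqref{sys2}. In both cases \eqref{eps}, \eqref{diag} and \eqref{comp} give
\begin{gather}
|L_{z_a}v^i_a|\le C\eps_i|\nabla v^i|+C\ell_i^{-1}|v^i|\quad\text{on }B_i,\label{ineq}\\
|v^i|\le C|v^j|\quad\text{if }B_i\cap B_j\ne\emptyset,\qquad c\lambda^{-m/2}|u|\le|v^i|\le C\lambda^{m/2}|u| .\label{norms}
\end{gather}

\subsection{The Carleman estimate}
Let $\|\cdot\|$ be the norm of $L^2(B_i,e^{2\lambda\varphi}dx)$. Let $L=L_z$ with $z\in K$, and let $w\in C_0^\infty(B_i)$. For smooth $\varphi$, the operator $\mathcal A=L-\lambda L\varphi$ satisfies $\mathcal A^*\mathcal A-\mathcal A\mathcal A^*=2\lambda L\overline L\varphi$. Hence
\[
\|Lw\|^2\ge2\lambda\int(L\overline L\varphi)|w|^2e^{2\lambda\varphi}dx .
\]
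By \eqref{phi1} and \eqref{key}, our $\varphi$ satisfies $L\overline L\varphi\ge cM/(\lambda\ell_i^2)$ on $B_i$. Mollifying $\varphi$ and passing to the limit, we obtain
\begin{equation}\label{car1}
\|w\|\le CM^{-1/2}\ell_i\|Lw\| .
\end{equation}
Plancherel's theorem applied to $e^{\lambda\varphi}w$, together with $|\nabla\varphi|\le C$, gives $\|\nabla w\|\le C\|Lw\|+C\lambda\|w\|$. Since $\eps_i\lambda\ell_i=1$,
\begin{equation}\label{car2}
\eps_i\|\nabla w\|\le C(\eps_i+M^{-1/2})\|Lw\| .
\end{equation}

Take $\chi\in C_0^\infty(B_i)$ with $\chi=1$ on $B_i'$, $0\le\chi\le1$ and $|\nabla\chi|\le C/\ell_i$. Put $Y=\sum_a\|L_{z_a}(\chi v_a^i)\|$. By \eqref{ineq} and \eqref{car2},
\[
Y\le C\eps_i\|\nabla(\chi v^i)\|+C\ell_i^{-1}\|v^i\|\le C(\eps_i+M^{-1/2})Y+C\ell_i^{-1}\|v^i\| .
\]
For large $M$ and $\lambda$ the first term on the right is absorbed. Then \eqref{car1} gives
\begin{equation}\label{local}
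\int_{B_i'}|v^i|^2e^{2\lambda\varphi}dx\le\frac CM\int_{B_i}|v^i|^2e^{2\lambda\varphi}dx .
\end{equation}

We sum \eqref{local} over $i$. Every point of $B_i\cap D_{r/2}$ lies in some $B_j'$. By \eqref{norms} and bounded overlap, the contribution of $D_{r/2}$ to the right-hand side is at most $C/M$ times the left-hand side. We fix $M$ large enough to absorb it. This gives
\[
\int_{D_{r/2}}|u|^2e^{2\lambda\varphi}dx\le C\lambda^{2m}\int_{D_{3r/4}\setminus D_{r/2}}|u|^2e^{2\lambda\varphi}dx
\]
for all large $\lambda$. By \eqref{phi2}, letting $\lambda\to\infty$ shows that $u=0$ on the set $\{x\in D_{r/2}:\varphi(x)>\varphi(0)-c_1r/4\}$. This set is a neighborhood of $0$, which contradicts $0\in\supp u$. The proof of Proposition~\ref{p.sys} is complete.

\section{Proof of Lemma~\ref{l.roots}}\label{s.roots}
\subsection{Distance to a complex algebraic curve}
Let $\mathcal D\not\equiv0$ be a complex polynomial in two variables of degree at most $n$. We claim that there are admissible functions $g_1,\dots,g_J$, with $J$ depending only on $n$, such that
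\begin{equation}\label{curve}
\dist\big(x,\{z\in\C^2:\mathcal D(z)=0\}\big)\ge c(n)\min_l|g_l(x)|,\qquad x\in\R^2 .
\end{equation}

Fix pairwise non-parallel unit vectors $e_0,\dots,e_n\in\R^2$, and put
\[
E=\bigcup_kE^k,\qquad E^k=\{x\in\R^2:\mathcal D(x+i\sigma e_k)=0\text{ for some }\sigma\in\R\}.
\]
All but finitely many lines parallel to $e_k$ meet $E^k$ in at most $n$ points. So $E$ has measure zero. The sets $E$ form a semialgebraic family in the coefficients of $\mathcal D$. By Section~\ref{s.prelim}, there are admissible $g_1,\dots,g_J$ with $\dist(x,E)\ge\min_l|g_l(x)|/\sqrt2$.

Let $0<\rho\le\dist(x,E)$. The polynomial $\sigma\mapsto\mathcal D(x+\sigma e_k)$ has no complex zeros in $|\sigma|<\rho$. Hence $|\partial_{e_k}^j\mathcal D(x)|\le C\rho^{-j}|\mathcal D(x)|$. For $j\le n$ the operators $\partial_{e_k}^j$, $k=0,\dots,n$, span all derivatives of order $j$. By Taylor's formula, $\mathcal D\ne0$ on the complex ball of radius $c\rho$ about $x$. This proves \eqref{curve}.

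\subsection{Polynomial approximations of $\Pi$}
We may assume that $\pi_j\in C_0^\infty(\R^2)$. Fix $x\in D$, and let $\mathbb B(\rho)$ be the ball of radius $\rho$ about $x$ in $\C^2$. Put $N=96m$.

For $j\ge0$ let $a_j$ be a point of $2^{-j}\mathbb Z^2$ nearest to $x$. Let $\Pi_j$ be obtained from $\Pi$ by replacing the coefficients by their Taylor polynomials of degree $N-1$ at $a_j$. Put $\Pi_{-1}=\zeta^m$. On $\mathbb B(2^{-j})$, the coefficients of $\Pi_j$ and $\Pi_{j-1}$ and their gradients are uniformly bounded, and
\begin{equation}\label{taylor}
|\Pi_j-\Pi_{j-1}|\le C2^{-jN}\ \text{ on }\mathbb B(2^{-j}),\qquad|\Pi-\Pi_j|\le C2^{-jN}\ \text{ on }\mathbb B(2^{-j})\cap\R^2 .
\end{equation}

Let $\mathcal D_j$ be the discriminant in $\zeta$ of the product of the distinct monic irreducible factors of $\Pi_j\Pi_{j-1}$. It is a non-zero polynomial of degree bounded in terms of $m$. Put
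\[
\rho_j=\min\big(2^{-j},\dist(x,\{\mathcal D_j=0\})\big).
\]
On $\mathbb B(\rho_j)$ both $\Pi_j$ and $\Pi_{j-1}$ split into linear factors with holomorphic roots.

As $x$ runs over $D$, only $O(4^j)$ different polynomials $\mathcal D_j$ occur. By \eqref{curve} there is a set $\mathcal G_j$ of $O(4^j)$ admissible functions, independent of $x$, such that
\begin{equation}\label{rho}
\rho_j^{\beta-1}\le C2^j+C\sum_{g\in\mathcal G_j}|g(x)|^{\beta-1}.
\end{equation}

\subsection{Comparison of consecutive approximations}
Let $y\in D$ and $h=|x-y|>0$. Let $i\ge0$ be the first index with $\rho_i<8h$. For $j<i$ let $\mathrm{Lip}_j$ be the supremum over $\mathbb B(h)$ of the gradients of the roots of $\Pi_j$. Thus $\mathrm{Lip}_{-1}=0$. We claim that
\begin{equation}\label{tele}
\mathrm{Lip}_j\le\mathrm{Lip}_{j-1}+C2^{-3j}\rho_j^{\beta-1},\qquad0\le j<i .
\end{equation}

Write $\rho=\rho_j$. Let $\zeta$ be a holomorphic root of $\Pi_j$ on $\mathbb B(\rho)$. Let $d_1,\dots,d_m$ be its differences with the roots of $\Pi_{j-1}$. They are bounded by a constant $C_0$, and by \eqref{taylor} their product is $O(2^{-jN})$. So for some $b$, the mean of $\log|d_b/C_0|$ over $\mathbb B(\rho/4)$ is at most $C-96j\log2$.

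This function is subharmonic and non-positive. For $z\in\mathbb B(\rho/4)$, the ball of radius $\rho/2$ about $z$ lies in $\mathbb B(\rho)$, contains $\mathbb B(\rho/4)$, and has $16$ times its volume. The mean value inequality gives $|d_b|\le C2^{-6j}$ on $\mathbb B(\rho/4)$.

By \eqref{hold}, a continuous root maps $\mathbb B(\rho)$ into a connected subset of a union of $m$ discs of radius $C\rho^{2\beta}$. So its oscillation is $O(\rho^{2\beta})$. Therefore, on $\mathbb B(\rho/4)$,
\[
|d_b-d_b(x)|\le C\min(2^{-6j},\rho^{2\beta})\le C2^{-3j}\rho^\beta .
\]
Cauchy's estimate on $\mathbb B(\rho/8)\supset\mathbb B(h)$ now gives \eqref{tele}.

Finally, we compare $Z$ with the roots of $\Pi_{i-1}$ at $x$ and at $y$. By \eqref{hold} and \eqref{taylor},
\[
d(Z(x),Z(y))\le\mathrm{Lip}_{i-1}h+C2^{-6i};
\]
for $i=0$ this is trivial. Also $d(Z(x),Z(y))\le Ch^{2\beta}$ by \eqref{hold}. Since $\rho_i<8h$, these two bounds and \eqref{tele} give
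\[
d(Z(x),Z(y))\le\mathrm{Lip}_{i-1}h+C2^{-3i}h^\beta\le Ch\sum_{j\ge0}2^{-3j}\rho_j^{\beta-1}.
\]
Now insert \eqref{rho}. The coefficients are summable because $\sum2^{-3j}4^j<\infty$. Any constant is bounded on $D$ by a multiple of $|x_1|^{\beta-1}$, and the function $x_1$ is admissible. This gives \eqref{kappa} and completes the proof of Lemma~\ref{l.roots}.

\section{Proofs of Lemmas~\ref{l.prim}, \ref{l.div} and \ref{l.model}}\label{s.aux}
\subsection{Proof of Lemma~\ref{l.prim}}
The operator $\mathcal Q=\prod_{j=-3}^3(\partial_\phi-ij)$ has order $7$ and polynomial coefficients. It annihilates all polynomials of degree at most $3$. So it contains no terms of order less than $4$, that is, $\mathcal Q=\sum_{4\le|\alpha|\le7}q_\alpha(x)\partial^\alpha$. Its transpose is $-\mathcal Q$. Hence
\[
\mathcal Qr=-\sum_{4\le|\alpha|\le7}(-\partial)^\alpha(q_\alpha r)=\Div(\mathcal Br)
\]
with $\mathcal B$ of order at most $3$. If $\partial_\phi r=inr$, then $\mathcal Qr=\gamma_n^{-1}r$ with $\gamma_n^{-1}=\prod_{j=-3}^3i(n-j)$.

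\subsection{Proof of Lemma~\ref{l.div}}
Let $C_{ij}(x,\theta)=-C_{ji}(x,\theta)$ be fields of cubic forms in $\theta$. Then the quartic field $N[C]=\sum_{i,j}\theta_i\partial_jC_{ij}$ satisfies $\Div N[C]=0$, because $\partial_i\partial_j$ is symmetric in $i,j$. We subtract two such fields from $G$.

First take
\[
C^1_{ij}=(\nu_ie_j-\nu_je_i)\,\varpi,\qquad\varpi=(\nu\cdot\theta)^2(h_1\,\nu\cdot\theta+h_2\,e\cdot\theta).
\]
Differentiate with $\theta$ fixed, and then set $\theta=\nu(x)$. Since $\nu\cdot\partial_j\nu=0$ and $e\cdot\nu=0$, we get
\[
\varpi=h_1,\qquad\partial_j\varpi=\partial_jh_1+h_2\,\nu\cdot\partial_je,\qquad\sum_i\theta_i(\nu_ie_j-\nu_je_i)=e_j .
\]
Thus $N[C^1](x,\nu)=\partial_eh_1+\mu h_1+Hh_2$. By \eqref{normal}, the field $G'=G-N[C^1]$ vanishes for $\theta$ parallel to $\nu(x)$.

Put $\theta^\perp=\theta-(\nu\cdot\theta)\nu$. Then $G'=\theta^\perp\cdot\mathbf g$, where $\mathbf g=\int_0^1(\nabla_\theta G')(x,(\nu\cdot\theta)\nu+\sigma\theta^\perp)\,d\sigma$ is cubic in $\theta$. Hence
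\[
G'=\sum_{i,j}\theta_i\nu_jC^2_{ij},\qquad C^2_{ij}=\mathbf g_i\nu_j-\nu_i\mathbf g_j .
\]
The function $w=-\sin\Theta\cos\Theta/|\nabla\Theta|$ satisfies
\[
\partial_jw=\nu_j-\cos\Theta\,\big(2\nu_j\cos\Theta+\sin\Theta\;\partial_j|\nabla\Theta|^{-1}\big).
\]
Therefore $G'-N[wC^2]=fb$, where
\[
\rho b=\sum_{i,j}\theta_i\Big(\big(2\nu_j\cos\Theta+\sin\Theta\;\partial_j|\nabla\Theta|^{-1}\big)C^2_{ij}+\frac{\sin\Theta}{|\nabla\Theta|}\,\partial_jC^2_{ij}\Big).
\]
This field has the required form, and $\Div G=\Div(fb)$.

\subsection{Proof of Lemma~\ref{l.model}}
Fix a smooth even $V>0$ with $V=e^{-|s|}$ for $|s|\ge1$. Let $q_0$ be a large constant, to be fixed below. Choose an even $q\in C_0^\infty(\R)$ with
\begin{equation}\label{q}
q=q_0\ \text{ on }[-1,1],\qquad|q'|\le\tfrac14,\qquad\int_1^\infty q'(s)e^{-s}ds=0 .
\end{equation}
To find it, start from an even compactly supported function equal to $q_0$ on a long interval, with slope at most $\frac18$ in absolute value. The integral in \eqref{q} is then small. It is cancelled by adding a small multiple of a fixed even non-negative bump supported in $1<|s|<2$.

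Take $S>1$ with $\supp q\subset(-S,S)$, and put $\gamma=\int_0^\infty q$. Let $p$ be the even function with $p''=q$ and $p=\gamma|s|$ for $|s|\ge S$. Put $J(s)=\int_0^sq'V'$. By \eqref{q}, $J=0$ for $|s|\le1$ and for $|s|\ge S$, and $|J|\le V/4$ everywhere. Define
\begin{equation}
\begin{gathered}
Q(s,w)=Vw^4+2V''w^2+(J+4qV'+3q'V)w+V''''+3q^2V,\\
F(s;\eta_1,\tau)=V^{-1}\eta_1^4\,Q(s,p'-\tau/\eta_1).
\end{gathered}
\end{equation}
Then \eqref{m1} and \eqref{m2} hold.

We check positivity. For $|s|\le1$,
\[
Q\ge c(w^4+q_0^2)-C(w^2+q_0|w|+1),
\]
where $c,C$ depend only on $V$. The right-hand side is positive for all $w$ if $q_0$ is large. For $|s|\ge1$,
\[
Q/V\ge w^4+(2w^2-4|qw|+3q^2)-|w|+1\ge w^4+\tfrac23w^2-|w|+1>0 .
\]
The coefficient of $\tau^4$ in $F$ is $1$. So $F$ is positive.

To verify \eqref{m3}, fix $\tau\in\R$ and put $w=p'(s)-\tau$, so that $dw/ds=q$. Let
\[
A_1=Vw^3+V''w+J-qV',\qquad A_2=V'w^2+3qVw+V''' .
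\]
Direct differentiation, using $J'=q'V'$, gives $dA_1/ds=wA_2$ and $dA_2/ds+wA_1=Q$. Hence
\[
\frac d{ds}\Big((A_2-iA_1)e^{i(p-\tau s)}\Big)=Q\,e^{i(p-\tau s)}.
\]
Since $A_1$ and $A_2$ decay exponentially, $\int F(s;1,\tau)Ve^{ip}e^{-i\tau s}ds=0$. This integral is the Fourier transform at $\tau$ of the left-hand side of \eqref{m3}. So \eqref{m3} holds.

\section{Proof of Lemma~\ref{l.waves}}\label{s.waves}
We write $P=P_{W^+}$ and omit the index $k$ where no confusion can arise.

\subsection{Approximate solutions}
Put $\hat t=(t-t_k)/\delta\in[-1,2]$. Expand $e^{-\Phi}Pe^\Phi$ in powers of $n$. The coefficient of $n^4$ vanishes, because $\tau_k$ is a root of $W^+$. The coefficient of $(in)^3$ is
\[
\partial_\tau W^+\,\partial_t+\partial_\eta W^+\cdot\partial_y+\tfrac12\,\partial_\tau^2W^+\,\tau_k'+O(1),
\]
where the derivatives of $W^+$ are taken at that root, and $O(1)$ is a function coming from the third order part of $P$. For $2\le j\le4$, the coefficient of $n^{4-j}$ is a differential operator in $(y,\hat t)$ with coefficients $O(\delta^{-j})$.

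By \eqref{Wtau} and \eqref{tauder}, $(\partial_\tau W^+)^{-1}$ and $\tau_k'$ are $O(\sqrt k)$. All these bounds persist under differentiation in $(y,\hat t)$, because $\delta/(\omega_k-t)$ is bounded. Therefore
\begin{equation}\label{conj}
e^{-\Phi}Pe^\Phi=(in)^3\delta^{-1}\,\partial_\tau W^+\,(\partial_{\hat t}+\mathcal R).
\end{equation}
Here $\mathcal R$ is a differential operator of order at most $4$ in $(y,\hat t)$. Its coefficients do not depend on $y_1$, and together with all their derivatives they are
\[
O\big(\delta k+\sqrt k/(n\delta)\big)=O(k^{-1/4}).
\]

Let $\mathcal I$ denote integration in $\hat t$ from $0$, and put $a^{(N)}=\sum_{j=0}^N(-\mathcal I\mathcal R)^j1$. Then $(\partial_{\hat t}+\mathcal R)a^{(N)}=\mathcal R(-\mathcal I\mathcal R)^N1$. So there are increasing constants $C_N$ such that, in the variables $(y,\hat t)$,
\[
\|a^{(N)}-1\|_{C^N}\le C_Nk^{-1/4},\qquad\|(\partial_{\hat t}+\mathcal R)a^{(N)}\|_{C^N}\le C_Nk^{-(N+1)/4}.
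\]
Let $N(k)$ be the largest $N\le k$ with $C_N\le k^{1/20}$. Then $N(k)\to\infty$. The function $u=e^\Phi a^{(N(k))}$ has properties (i) and (ii).

\subsection{Exact solutions in thin shells}
Let $j\in\{k,k+1\}$, and put $\vartheta=\vartheta_j$, $\Sigma=\{|t-t_j|<4\vartheta\}$ and $\sigma=n\Im\tau_k(t_j)$. Since $n|\tau_k'|\vartheta^2=o(1)$, the function $E_k$ is comparable on $\Sigma$ to $E_k(t_j)e^{-\sigma(t-t_j)}$.

Let $Q$ be the transpose of $e^{\sigma t}Pe^{-\sigma t}$ with respect to $dy\,dt$. Let $Q_0=W^+(t_j;\partial_y,\partial_t+\sigma)$, which has constant coefficients. For $w\in C_0^\infty(\Sigma)$ put $\|w\|_*=\sum_{l\le4}n^{4-l}\|\nabla^lw\|$, with $L^2$ norms.

On each Fourier mode in $y$, the operator $Q_0$ is a product of four factors $\partial_t-z$ with $z\in\C$. For a function $g$ with compact support in an interval of length $8\vartheta$ we have $\|g\|\le8\vartheta\|g'-zg\|$, uniformly in $z$. Indeed, one integrates from the endpoint for which the exponential kernel is bounded by $1$. Hence $\|w\|\le C\vartheta^4\|Q_0w\|$. By ellipticity and the bound $|\sigma|\le Cn$,
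\[
\|w\|_*\le C\|Q_0w\|+Cn^4\|w\|\le Ck^4\|Q_0w\| .
\]
On the other hand, $\|(Q-Q_0)w\|\le C(\vartheta+1/n)\|w\|_*\le Ck^{-19}\|w\|_*$. For large $k_0$ it follows that $\|w\|\le C\|Qw\|$.

By the Hahn--Banach theorem there is a function $v$ on $\Sigma$ with
\[
Pv=Pu,\qquad\|v/E_k\|_{L^2(\Sigma)}\le C\|Pu/E_k\|_{L^2(\Sigma)} .
\]
Since $P$ commutes with $\partial_{y_1}$, we may replace $v$ by its Fourier component of frequency $n$ in $y_1$.

In the variables $(ny,nt)$, the operator $n^{-4}e^{\sigma t}Pe^{-\sigma t}$ is uniformly elliptic, with coefficients bounded together with all derivatives. Also $n\vartheta\ge1$. Interior elliptic estimates and property (ii) therefore show that $e^{-\Phi}v$ is negligible for $|t-t_j|\le3\vartheta$.

Take a cutoff $\chi_0((t-t_j)/\vartheta)$, where $\chi_0=1$ on $[-2,2]$ and $\supp\chi_0\subset(-3,3)$. Subtract its product with $v$ from $u$. This changes the amplitude by a negligible function independent of $y_1$, so (i) and (ii) are preserved. It also makes $Pu=0$ for $|t-t_j|\le2\vartheta_j$. The shells for $j=k$ and $j=k+1$ are disjoint, so doing this in both gives (iii). The proof of Lemma~\ref{l.waves} is complete.

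\end{document}
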